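\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\proofname}{\bf Proof}
\renewcommand{\qedsymbol}{{\bf Q.E.D.}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ft}{{\mathfrak t}}
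\newcommand{\fz}{{\mathfrak z}}
\newcommand{\bx}{{\bf x}}
\newcommand{\st}{{\rm st}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Uc}{U^{\rm cyc}}

\begin{document}

\title[Lagrangian subalgebras and cluster structures]
{Lagrangian subalgebras and generalized cluster structures on simple
Poisson Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the geometry of Lagrangian subalgebras of $\fg\oplus\fg$, we study the
Gekhtman--Shapiro--Vainshtein conjecture for periodic Belavin--Drinfeld data.
Let $G$ be simply connected of type $B_n$, $C_n$, $D_{2n}$, $E_7$, $E_8$, $F_4$
or $G_2$. We prove that for every Belavin--Drinfeld Poisson Lie structure on
$G$, the ring $\C[G]$ is a generalized upper cluster algebra, in the sense of
Chekhov and Shapiro, compatible with the bracket. In every type, the same holds
for the Poisson homogeneous structure defined by an arbitrary Belavin--Drinfeld
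triple and its image under $-w_0$. The exchange polynomials are binomials and
characteristic polynomials attached to double cosets in $G\times G$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a simply connected complex simple algebraic group with Lie algebra
$\fg$. On $\fd=\fg\oplus\fg$ consider the difference $\langle\,,\,\rangle$ of the
Killing forms of the two summands. A subalgebra of $\fd$ is {\it Lagrangian} if
it equals its own orthogonal; the diagonal $\fg_\Delta$ is an example. Two
Lagrangian subalgebras $\fl,\fl'$ complementary to $\fg_\Delta$ determine a
Poisson bracket $\{\,,\,\}_{\fl,\fl'}$ on $G$, which makes $G$ a Poisson Lie
group when $\fl=\fl'$. Belavin and Drinfeld \cite{BD} showed that, up to
conjugation, such subalgebras fall into finitely many classes. A class is
indexed by a {\it BD-triple} $(S,T,d)$, where $d:S\to T$ is a nilpotent isometry
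between two sets of simple roots.

A (generalized) cluster structure on $G$ is {\it regular} if its variables lie
in $\C[G]$, and {\it complete} if its upper cluster algebra is $\C[G]$. It is
{\it compatible} with a bracket if every extended cluster $(x_i)$ is
log-canonical, that is, if all the ratios $\{x_i,x_j\}/x_ix_j$ are constant.
Gekhtman, Shapiro and Vainshtein conjectured in \cite{GSV12} that every class of
Poisson Lie structures above has a regular, complete and compatible cluster
structure. It was later understood that exchange relations with more than two
terms must be allowed \cite{GSVple}. We refer to the corrected statement, as
formulated in \cite{Vol} and \cite{GV}, as the {\it GSV conjecture}. It has also
been extended to pairs $\fl\neq\fl'$.

Let $w_0$ be the longest element of the Weyl group, and write
$\alpha^*=-w_0\alpha$. A pair of BD-triples with isometries $d,d'$ is {\it
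aperiodic} if the partial map $d\circ{*}\circ d'^{-1}\circ{*}$ is nilpotent, and
{\it periodic} otherwise.

\begin{exam}
For the trivial triple the cluster structure comes from \cite{BFZ}, and its
completeness is proved in \cite{QY}. For $SL_n$ the conjecture holds for all
aperiodic pairs \cite{GSVple,GSVuni}. Eisner and Stella \cite{ES} have recently
constructed seeds for aperiodic pairs in all types, with $Sp_{2n}$ as their main
case. For periodic pairs, special data in type $A$ are studied in
\cite{GSVper,GSV26}.
\end{exam}

\begin{exam}
Suppose that $w_0=-1$ and $\fl=\fl'$. The partial map above is then the identity
of $T$, so {\it every} non-standard Poisson Lie structure is periodic. None of
them is covered by the results on aperiodic pairs, and we know of no earlier
general result on periodic pairs outside type $A$.
\end{exam}

In this paper we treat all the structures in the second example. Define the {\it
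mirror} of $(S,T,d)$ to be the BD-triple $(S^*,T^*,{*}\circ d\circ{*})$. Our main
results are as follows (Theorem \ref{thm_main} and Corollary \ref{cor_main}).

\smallskip
{\it
1) For every $G$ and every BD-triple, there is a regular and complete
generalized cluster structure on $G$ which is compatible with
$\{\,,\,\}_{\fl,\fl'}$ for all $\fl$ in the class of the triple and all $\fl'$ in
the class of its mirror.

2) The GSV conjecture holds for all Belavin--Drinfeld Poisson Lie structures on
the groups of types $B_n$, $C_n$, $D_{2n}$, $E_7$, $E_8$, $F_4$ and $G_2$.
}
\smallskip

Generalized cluster structures are understood in the sense of Chekhov and
Shapiro \cite{CS}, with coefficients that are monomials in the frozen variables
(Definition \ref{dfn_seed}). The variant in \cite{GSV18} further restricts the
exponents of these monomials. We verify that restriction for all triples in
types $A$ and $C$, and under a condition on the Dynkin diagram in the other
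types (Proposition \ref{prop_floor}). We do not claim it for the remaining
triples. We also make no claim about pairs that are not mirrors of each other.

Our starting point is the method of Evens and Lu \cite{EL}, who build on Yakimov
\cite{Yak}. One attaches a subgroup $R\subset G\times G$ to a Lagrangian
subalgebra and reduces double cosets to conjugacy classes in a Levi factor. One
then uses transversality to the diagonal to identify intersections of orbits
with torus orbits of symplectic leaves. In Section \ref{sec_phi} this gives a map
$\phi$ from an open part of $G$ to a product of groups $PGL_m$, whose class
functions are Casimirs.

The new step is to pass from $\fl$ to a nearby Lagrangian subalgebra that meets
$\fg_\Delta$ in the Lie algebra of a unipotent group $A$. The quotient
$A\backslash G$ is Poisson, and the characteristic polynomial of $\phi$ moves
freely along the general $A$-orbit. Thus an open part of $G$ is the product of a
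part of $A\backslash G$ with an affine space of characteristic polynomials. In
Section \ref{sec_torus} we deduce that $G$ contains an open log-canonical torus.
In Sections \ref{sec_charts} and \ref{sec_boundary} we recover the seed from the
divisors at the boundary of this torus.

Several ingredients come from elsewhere. The map $\zeta$ of Proposition
\ref{prop_zeta} is a restriction of the Poisson map of \cite{GSVuni}, for which we
give a short proof. Cyclic vectors and characteristic polynomials were brought
into the subject in \cite{GSV18}; see also \cite{GV}. The linear algebra in Lemma
\ref{lem_A} is the single-input pole placement theorem of control theory
\cite{Won}. Section \ref{sec_charts} is close in spirit to the use of
factoriality in \cite{GLS,GY} and to the description of mutation by blow-ups in
\cite{GHK}.

\section{The Poisson structures defined by two Lagrangian subalgebras}

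\begin{nota}
Fix opposite Borel subgroups $B=HN$ and $B^-=HN^-$, and let $\Gamma$ be the set
of simple roots. For $S\subset\Gamma$, let $P_S=M_SN_S\supset B$ and
$P_S^-=M_SN_S^-\supset B^-$ be the parabolic subgroups of type $S$, and let $w_S$
be the longest element of the Weyl group of $M_S$. Let $G_S$ be the adjoint group
of $M_S$, and let $\chi_S$ denote the projections from $P_S$ and $P_S^-$ to $G_S$.
We identify $N^S=N\cap M_S$ with its image in $G_S$. The flag variety of $G_S$ is
$\cB_S$, and $B_S,B_S^-\in\cB_S$ are the images of $B,B^-$. Gothic letters denote
Lie algebras. We regard $G$ as the diagonal of $D=G\times G$.
\end{nota}

\subsection{The bracket}

Let $\fl,\fl'$ be Lagrangian subalgebras complementary to $\fg_\Delta$. For a
function $f$ defined near $g\in G$, let $\xi_f\in\fl$ and $\xi_f'\in\fl'$ be
determined by
\[
\langle\xi_f,x\rangle=df(xg),\qquad \langle\xi_f',x\rangle=df(gx),
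\qquad x\in\fg_\Delta .
\]
Then $\xi_f-\Ad_g\xi'_f$ is orthogonal to $\fg_\Delta$, so
\begin{equation}\label{eq_ham}
X_f(g)=\xi_f\,g-g\,\xi_f'
\end{equation}
is tangent to $G$. Set $\{f_1,f_2\}_{\fl,\fl'}=X_{f_1}f_2$. Up to sign, this is
the Poisson bracket attached to a pair of $r$-matrices in
\cite[Section 2.2]{GSVuni}. We write $G_{\fl,\fl'}$ for the resulting Poisson
variety. Three facts follow directly from (\ref{eq_ham}).

1) The Hamiltonian vectors at $g$ form the space $T_gG\cap(\fl g+g\fl')$. In
particular, if $Q,Q'\subset D$ have Lie algebras containing $\fl,\fl'$, then each
$G\cap QxQ'$ is a union of symplectic leaves.

2) Multiplication $G_{\fl,\fl'}\times G_{\fl',\fl''}\to G_{\fl,\fl''}$ is Poisson,
because the two middle terms cancel.

3) Inversion $G_{\fl,\fl'}\to G_{\fl',\fl}$ is anti-Poisson.

\begin{lem}\label{lem_red}
Let $A\subset G$ be a closed connected subgroup, and let $\fm$ be a Lagrangian
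subalgebra such that $\fm=\fa_\Delta\oplus(\fm\cap\fl)$. Then the bracket
$\{\,,\,\}_{\fl,\fl'}$ of two left $A$-invariant functions is $A$-invariant, and
it depends only on $\fm$ and $\fl'$.
\end{lem}

\begin{proof}
We have $\fm\cap\fg_\Delta=\fa_\Delta$. The inclusion
$\fl\cap\fm\subset\fl\cap\fa_\Delta^\perp$ is an equality by dimension, so
$\xi_f\in\fm$ when $f$ is $A$-invariant. Two elements of $\fm$ that define the
same functional on $\fg_\Delta$ differ by an element of $\fa_\Delta$. Hence
$X_f(g)$ modulo $\fa g$ depends only on $\fm$ and $\fl'$. It is $A$-invariant
because $\Ad_A\fm=\fm$.
\end{proof}

\subsection{Belavin--Drinfeld triples}

Let $(S,T,d)$ be a BD-triple. Nilpotency means that no non-empty subset of $S$ is
stable under $d$. It implies that the differences $\alpha-d\alpha$, $\alpha\in S$,
are linearly independent. It also implies that every connected component of $S$
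is of type $A$. Indeed, any other component contains either the multiple edge of
$\Gamma$ or the branch vertex with its three neighbors, and $d$ would then fix a
vertex.

Let $\gamma:G_S\to G_T$ be the isomorphism that acts on Chevalley generators by
$d$. We also write $\gamma$ for the nilpotent endomorphism $N\to N^S\to N^T$ of
$N$ and for its differential. Let $\gamma^*$ be the endomorphism of $\fn^-$ defined
in the same way by $d^{-1}$. The map
\[
\Lambda(n)=\gamma(n)^{-1}n
\]
is an automorphism of the variety $N^T$, with inverse
$u\mapsto\cdots\gamma^2(u)\gamma(u)u$.

The {\it class} of $(S,T,d)$ consists of the Lagrangian subalgebras
\begin{equation}\label{eq_l}
\fl=V+\{(x,\gamma x):x\in\fn\}+\{(\gamma^*x,x):x\in\fn^-\}.
\end{equation}
Here $V\subset\fh\oplus\fh$ is any Lagrangian subspace which is complementary to
$\fh_\Delta$ and contains $(\alpha^\vee,(d\alpha)^\vee)$ for all $\alpha\in S$.
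Every class is non-empty, and every Lagrangian subalgebra complementary to
$\fg_\Delta$ is $G$-conjugate to one of the form (\ref{eq_l}); see \cite{BD,EL}.
Keeping $V$ and restricting $d$ to a subset of $S$ gives another such subalgebra.
For the empty subset we get $\fl^\st=V+(\fn\oplus\fn^-)$. Set
\[
R=\{(p,p^-)\in P_S\times P_T^-:\gamma(\chi_S(p))=\chi_T(p^-)\},
\]
and let $Z$ be the identity component of
$\{h\in H:\alpha(h)=(d\alpha)(h),\ \alpha\in S\}$. Comparing dimensions gives
\begin{equation}\label{eq_r}
\fr=\fl\oplus\fz_\Delta,\qquad \fr+\fg_\Delta=\fd .
\end{equation}

\subsection{Double Bruhat cells and the map $\zeta$}

The double Bruhat cell $G^{u,v}=BuB\cap B^-vB^-$ is a Poisson submanifold of
$G_{\fl^\st,\fl'^\st}$. By \cite[Theorem 1.2]{FZ}, factorization along a double
reduced word identifies an open subset of it with the torus
$H\times(\C^*)^{l(u)+l(v)}$. We call this subset a {\it factorization torus}. Left
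and right multiplications by $H$ act on it by translations, and its characters
are log-canonical for the standard bracket \cite{KZ}. A change of the Cartan parts
$V,V'$ adds a bivector generated by the two actions of $H$. Hence the characters
are log-canonical for all $V,V'$.

For $y\in G^{w_S,e}\subset M_S\cap B^-$, define $\bar y\in N^S$ by
$yB=\bar y\,w_SB$, and set
\[
\zeta(y)=\Lambda^{-1}(\gamma(\bar y))\,y\ \in\ P_S\cap P_T^- .
\]
This map is injective, and $\zeta(hyh')=h\zeta(y)h'$ for $h\in Z$, $h'\in H$.

\begin{prop}\label{prop_zeta}
1) If $F=\chi_S(\zeta(y))B_S\in\cB_S$, then $\chi_T(\zeta(y))B_T^-=\gamma(F)$. The
flag $F$ determines the coset $yH$.

2) The map $\zeta$ is Poisson from $G^{w_S,e}\subset G_{\fl^\st,\fl^\st}$ to
$G_{\fl,\fl^\st}$.
\end{prop}

\begin{proof}
Write $\zeta(y)=ny$, so that $n=\gamma(n)\gamma(\bar y)$. Then
$F=\chi_S(n)\bar yB_S^-$, and $\gamma(F)=nB_T^-=\chi_T(ny)B_T^-$. Thus $F$
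determines $n$, hence $\bar y$, hence $yH$. This proves 1).

For $F\in\cB_S$, let $F^+\subset P_S$ and $F^-\subset P_T^-$ be the Borel
subgroups with images $F$ and $\gamma(F)$. The pairs $(F^+,F^-)$ form one
$R$-orbit. Let $\mathcal Z$ be the set of $z\in G$ that conjugate $(B,B^-)$ into
this orbit. It is the intersection of $G$ with an $(R,B\times B^-)$-double coset,
so it is a union of leaves of $G_{\fl,\fl^\st}$. It is also a principal $H$-bundle
over the open set of those $F$ for which $F^+$ and $F^-$ are opposite. By 1) and a
dimension count, $\zeta$ is an open embedding into $\mathcal Z$.

Apply Lemma \ref{lem_red} to the group $N$ and to $\fm=V+(\fn\oplus\fn)$. It shows
that $G_{\fl,\fl^\st}$ and $G_{\fl^\st,\fl^\st}$ induce the same bracket on
$N\backslash G$. Since $N\zeta(y)=Ny$, and since $G^{w_S,e}\subset B^-$ embeds in
$N\backslash G$, the map $\zeta$ is Poisson.
\end{proof}

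\section{Double cosets and characteristic polynomials}\label{sec_phi}

From now on $\fl$ is in the class of $(S,T,d)$, and $\fl'$ is in the class of the
mirror triple $(S',T',d')$. Primes mark the objects attached to $\fl'$. The
bracket on $G$ is $\{\,,\,\}_{\fl,\fl'}$ unless stated otherwise. The torus
$\cT=Z\times Z'$ acts on $G$ by $g\mapsto hgh'^{-1}$.

\subsection{The map $\phi$}

Consider the open sets
\[
\Omega=P_S\dot w_0P_{S'}\times P_T^-\dot w_0P_{T'}^-\subset D,
\qquad U=G\cap\Omega .
\]
Since $S'=S^*$, conjugation by $\dot w_0$ maps $M_{S'}$ to $M_S$ and $N_{S'}$ to
$N_S^-$. Hence $g_1=p\dot w_0p'\in P_S\dot w_0P_{S'}$ defines an isomorphism
\[
\sigma_1(g_1)=\chi_S(p)\circ\Ad_{\dot w_0}\circ\chi_{S'}(p'):G_{S'}\longrightarrow G_S,
\]
independent of the decomposition of $g_1$. In the same way
$g_2\in P_T^-\dot w_0P_{T'}^-$ defines an isomorphism $G_{T'}\to G_T$. Composing it
with $\gamma'$ and $\gamma^{-1}$, we obtain $\sigma_2(g_2):G_{S'}\to G_S$. Set
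\[
\phi(g_1,g_2)=\sigma_2(g_2)\,\sigma_1(g_1)^{-1}.
\]
Let $w_1=w_Sw_0$ and $w_2=w_Tw_0$. Both $\sigma_1(\dot w_1)$ and $\sigma_2(\dot w_2)$
send $\alpha\in S'$ to the simple root $-w_S(\alpha^*)$, by the definition of $d'$.
As $\Omega$ is connected, all values of $\phi$ are inner automorphisms. We thus
have a morphism $\phi:\Omega\to G_S$, and
\begin{equation}\label{eq_phi}
\phi\big((p,p^-)\,x\,r'\big)=\gamma^{-1}(\chi_T(p^-))\,\phi(x)\,\chi_S(p)^{-1}
\end{equation}
for $(p,p^-)\in P_S\times P_T^-$ and $r'\in R'$.

\begin{lem}\label{lem_phi}
1) The restriction $\phi:U\to G_S$ is a submersion.

2) Class functions of $\phi$ are $\cT$-invariant Casimirs. At a general point of
$G$, the Hamiltonian vectors and the vectors generated by $\ft={\rm Lie}\,\cT$
span a subspace of codimension $|S|$.
\end{lem}

\begin{proof}
By (\ref{eq_phi}), $\phi$ is a submersion on $\Omega$ and is constant along right
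$R'$-cosets. By (\ref{eq_r}), $T_gG+g\fr'=T_gD$. This gives 1).

Suppose that $\phi(x)=\phi(\tilde x)$. After multiplying $x$ on the right by an
element of $R'$, we may assume that $\sigma_1$ agrees at the two points, and then
so does $\sigma_2$. Hence $\tilde x\in(\ker\chi_S\times\ker\chi_T)\,x\,R'$. It
follows that the $(R,R')$-double cosets in $\Omega$ are exactly the preimages of
the conjugacy classes of $G_S$. By (\ref{eq_r}), the span in 2) at $g\in U$ is
$T_gG\cap(\fr g+g\fr')$. By 1), its codimension is that of the class of
$\phi(g)$, which is $|S|$ in general.
\end{proof}

\begin{nota}\label{nota_c}
For each connected component $C$ of $S$, put $m=|C|+1$. Identify the
corresponding factor of $G_S$ with $PGL_m$, so that $B_S$ becomes upper triangular
and $B_S^-$ lower triangular in a basis $e_1,\ldots,e_m$. Since $G$ is simply
connected, $\C[G]$ is factorial and ${\rm Pic}(U)=0$. We may therefore lift the
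$C$-component of $\phi$ to a morphism $\phi_C:U\to GL_m$. Write
\[
\det(t-\phi_C)=\sum_{s=0}^m(-1)^sc_{C,s}\,t^{m-s}.
\]
Thus $c_{C,0}=1$, and $c_{C,m}$ is a unit on $U$. Let $c:U\to\C^{|S|}$ have as
components all the $c_{C,s}$ with $0<s<m$. The $|S|$ functions
\[
\hat c_{C,s}=c_{C,s}^{\,m}/c_{C,m}^{\,s},\qquad 0<s<m,
\]
are algebraically independent $\cT$-invariant Casimirs, by Lemma \ref{lem_phi}.

The {\it Krylov spaces} of $\psi\in GL_m$ are the spans of
$e_1,\psi e_1,\ldots,\psi^{j-1}e_1$. Let $\Uc\subset U$ be the open set where $e_1$
is a cyclic vector of every $\phi_C$. For $g\in\Uc$, the Krylov spaces of the
$\phi_C(g)$ form a flag $K(g)\in\cB_S$.
\end{nota}

\subsection{The subgroup $A$}

Let $S_0$ be obtained from $S$ by deleting the first root $\alpha_C$ of each
component $C$. Objects attached to $(S_0,d(S_0),d)$ and the same $V$ carry the
subscript $0$. The group $Q=N^S\cap N_{S_0}$ is normal in $N^S$, and
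$N^S=QN^{S_0}$. In each factor $PGL_m$ it consists of the matrices $1+e_1\xi$, where
$\xi$ is a covector with $\xi(e_1)=0$. Define
\[
A=\{n\in N^T:\Lambda(n)\in\gamma(Q)\}.
\]
This is the equalizer of two homomorphisms $N^T\to N^T/\gamma(Q)$, so it is a
subgroup. The map $\Lambda$ identifies it, as a variety, with
$\gamma(Q)\cong\C^{|S|}$. On $N$ the maps $\gamma$ and $\gamma_0$ agree modulo
$\gamma(Q)$, and $Z_0$ commutes with $\gamma_0$. Hence $Z_0$ normalizes $A$.

\begin{lem}\label{lem_A}
1) The brackets $\{\,,\,\}_{\fl,\fl'}$ and $\{\,,\,\}_{\fl_0,\fl'}$ of two left
$A$-invariant functions are equal and $A$-invariant.

2) Left multiplication by $A$ preserves $U$ and $\Uc$, and $c$ maps each $A$-orbit
in $\Uc$ isomorphically onto $\C^{|S|}$.
\end{lem}

\begin{proof}
1) The subspace
\[
\fm=\big(\fl\cap(\fp_{S_0}\oplus\fg)\big)+({\mathfrak q}\oplus0)
\]
is a Lagrangian subalgebra. It contains $0\oplus\gamma({\mathfrak q})$, and so it
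contains $(x,x)=(x,\gamma x)+(0,x-\gamma x)$ for $x\in\fa$. By (\ref{eq_l}), both
$\fm\cap\fl$ and $\fm\cap\fl_0$ have codimension $|S|=\dim\fa$ in $\fm$. Both meet
$\fg_\Delta$ trivially. Now apply Lemma \ref{lem_red}.

2) Let $a\in A\subset P_S\cap P_T^-$, and put $u=\gamma^{-1}(\Lambda(a))\in Q$. By
(\ref{eq_phi}),
\begin{equation}\label{eq_feedback}
\phi(ag)=\chi_S(a)\,u\,\phi(g)\,\chi_S(a)^{-1}.
\end{equation}
The same formula holds for each $\phi_C$, with unipotent lifts of $u$ and
$\chi_S(a)$, because an invertible function on an affine space is constant. The
matrix $\chi_S(a)$ fixes $e_1$. The matrices $\psi$ and $u\psi=\psi+e_1\xi\psi$
have the same Krylov spaces. Hence $A$ preserves $\Uc$. Moreover,
\[
\det(t-u\psi)=\det(t-\psi)-\xi\psi\,{\rm adj}(t-\psi)\,e_1 .
\]
If $e_1$ is cyclic for $\psi$, the coefficients of ${\rm adj}(t-\psi)e_1$ form a
basis of $\C^m$. Then $\xi\mapsto\xi\psi\,{\rm adj}(t-\psi)e_1$ is a linear
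bijection from all covectors to the polynomials of degree less than $m$. The
constant term of the image is a non-zero multiple of $\xi(e_1)$. So, as $u$
varies, the coefficients of $t,\ldots,t^{m-1}$ take each value exactly once.
\end{proof}

\section{An open log-canonical torus in $G$}\label{sec_torus}

Choose factorization tori
\[
\TT_1\subset G^{w_{S_0},e},\qquad \TT_2\subset G^{w_1,w_2},\qquad
\TT_3\subset G^{w_{S'},e}.
\]
Give them the brackets of $G_{\fl^\st,\fl^\st}$, of $G_{\fl^\st,\fl'^\st}$, and the
negative of the bracket of $G_{\fl'^\st,\fl'^\st}$, respectively. By Proposition
\ref{prop_zeta} and facts 2) and 3) before Lemma \ref{lem_red}, the map
\[
\Psi:\TT_1\times\TT_2\times\TT_3\longrightarrow G_{\fl_0,\fl'},\qquad
\Psi(y,z,y')=\zeta_0(y)\,z\,\zeta'(y')^{-1},
\]
is Poisson. It is invariant under the free action
$(y,z,y')\mapsto(yh,h^{-1}zh',y'h')$ of $H\times H$, which is an action by
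translations. The quotient $Y$ is a torus with a log-canonical bracket, and $\Psi$
descends to $Y$. Since $l(w_1)=l(w_2)=l(w_0)-l(w_S)$ and
$l(w_S)-l(w_{S_0})=|S|$, we have $\dim Y=\dim G-|S|$.

\begin{prop}\label{prop_open}
The map $A\times Y\to G$, $(a,\eta)\mapsto a\Psi(\eta)$, is an isomorphism onto an
open subset $X$ of $\Uc$. The set $X$ is stable under $A$ and under $Z_0\times Z'$.
\end{prop}

\begin{proof}
Let $g=a\Psi(y,z,y')$. Then $g\in U$. Since $\gamma$ and $\gamma_0$ agree modulo the
normal subgroup $\gamma(Q)$ of $N^T$, we can write
\[
g=n\,y\,z\,\zeta'(y')^{-1},\qquad n\in N^T,\quad
\Lambda(n)=\gamma(\bar yu),\quad u\in Q .
\]
Here $\bar y\in N^{S_0}$ satisfies $yB=\bar y\,w_{S_0}B$. Put
$k=\chi_S(n)\bar y\in N^S$, so that $\gamma^{-1}(n)=ku$.

Let $F'\in\cB_{S'}$ be the flag attached to $y'$ by Proposition \ref{prop_zeta}.
Because $z\in Bw_1B$, the map $\sigma_1(z)$ sends $B_{S'}$ to $B_S$. Because
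$z\in B^-w_2B^-$, the map $\sigma_2(z)$ sends $B_{S'}^-$ to $B_S^-$. Using Proposition
\ref{prop_zeta} and $y\in M_S\cap B^-$, we find
\begin{equation}\label{eq_flags}
\sigma_1(g)F'=k\,w_{S_0}B_S,\qquad
\sigma_2(g)F'=\gamma^{-1}(n)B_S^-=k\,u\,B_S^- .
\end{equation}
In each factor, $w_{S_0}B_S$ is the flag defined by the ordered basis
$(e_1,e_m,\ldots,e_2)$, and $B_S^-$ is the flag defined by $(e_m,\ldots,e_2,e_1)$.
By (\ref{eq_flags}), $\psi=k^{-1}\phi_C(g)k$ sends the first flag to the image of the
second under $u$. Now $u$ acts trivially modulo $e_1$. So, for $j<m$, the vector
$e_1$ and the image under $\psi$ of the $j$-th space of the first flag span its
$(j+1)$-st space. The first flag is therefore the Krylov flag of $\psi$. Since
$ke_1=e_1$, we conclude that
\[
g\in\Uc,\qquad K(g)=k\,w_{S_0}B_S=\sigma_1(g)F'.
\]

We can now recover the parameters from $g$. First, $F'=\sigma_1(g)^{-1}K(g)$
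determines $y'H$. Next, the second equation of (\ref{eq_flags}) determines $n$.
Then $\Lambda(n)$ determines $\bar y$, and so $yH$. Finally $n$ and $yH$ determine
$a$, and $z$ is determined once $y$ and $y'$ are chosen in their cosets. Thus our
map is an injective morphism of smooth irreducible varieties of the same
dimension. By Zariski's main theorem it is an open embedding. The last assertion
follows from the equivariance of $\zeta_0$ and $\zeta'$, as $Z_0$ normalizes $A$.
\end{proof}

\begin{thm}\label{thm_torus}
The projection to $Y$ and the map $c$ give an isomorphism
$X\cong Y\times\C^{|S|}$. The open subset $\TT=Y\times(\C^*)^{|S|}$ of $G$ is a
$\cT$-stable torus whose characters are log-canonical. It does not depend on $V$
and $V'$.
\end{thm}

\begin{proof}
The isomorphism follows from Proposition \ref{prop_open} and part 2) of Lemma
\ref{lem_A}. The characters of $Y$ are $A$-invariant functions on $X$. By part 1)
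of that lemma, their brackets can be computed in $G_{\fl_0,\fl'}$ along $\Psi(Y)$,
so they are log-canonical. Each $c_{C,m}$ is a unit on $X$, hence a scalar multiple
of a character of $Y$. As $\hat c_{C,s}$ is a Casimir,
$\{\log c_{C,s},\cdot\}=\frac sm\{\log c_{C,m},\cdot\}$. Thus all characters of
$\TT$ are log-canonical. The set $\TT$ is $\cT$-stable because $X$ and the
$\hat c_{C,s}$ are $\cT$-invariant. The subspaces $V,V'$ were not used to define it.
\end{proof}

\section{Log-canonical charts and mutations}\label{sec_charts}

\subsection{Generalized seeds}

We recall the generalized cluster structures of \cite{CS}, with normalized
coefficients of geometric type. Write $[b]_+=\max(b,0)$.

\begin{dfn}\label{dfn_seed}
A {\it seed} consists of free generators $\bx=(x_1,\ldots,x_\ell)$ of $\C(G)$, each
declared {\it mutable} or {\it frozen}, and, for every mutable $k$, an {\it exchange
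polynomial}
\[
P_k=\sum_{s=0}^{m_k}p_{k,s}\,u_k^{\,s}v_k^{\,m_k-s},\qquad
u_k=\prod_jx_j^{[\beta_{kj}]_+},\quad v_k=\prod_jx_j^{[-\beta_{kj}]_+}.
\]
Here $m_k\geq1$, the products run over mutable $j$, and the $\beta_{kj}$ are integers
such that $(b_{kj})=(m_k\beta_{kj})$ is skew-symmetrizable. The $p_{k,s}$,
$0\le s\le m_k$, are monomials in the frozen variables with no common factor.

{\it Mutation} at $k$ replaces $x_k$ by $x_k'=P_k/x_k$. It changes the signs of the
$k$-th row and column of $(b_{ij})$, and replaces the other entries by
\[
b_{ij}+[b_{ik}]_+[b_{kj}]_+-[-b_{ik}]_+[-b_{kj}]_+ .
\]
It reverses the sequence $(p_{k,s})$. For $i\ne k$ it replaces $p_{i,s}$ by
$p_{i,s}\,q^{s\beta_{ik}}$, up to the normalizing factor common to all $s$. Here
$q=p_{k,m_k}$ if $\beta_{ik}>0$, and $q=p_{k,0}$ otherwise.

A {\it generalized cluster structure} is a mutation class of seeds. Its {\it upper
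cluster algebra} is the intersection, over all its seeds, of the polynomial rings
in $\bx$ with the mutable variables inverted.
\end{dfn}

\subsection{The boundary divisors of a chart}

\begin{dfn}
A {\it chart} is a log-canonical set $\bx$ of free generators of $\C(G)$ such that

1) the $x_j$ are pairwise non-associate primes of $\C[G]$, and
$\C[G][\bx^{-1}]=\C[\bx^{\pm1}]$;

2) each $x_j$ is a $\cT$-eigenvector, and each $\hat c_{C,s}$ is a scalar multiple
of a Laurent monomial in $\bx$.

\noindent
A prime divisor of $G$ is {\it horizontal} if the $\hat c_{C,s}$ are units at its
generic point and their restrictions to it are algebraically independent.
\end{dfn}

Given a chart, let $E_k=\{x_k=0\}$. Let $L_k$ be the ring of Laurent polynomials in
the $x_j$ with $j\neq k$, and let $I_k\subset L_k$ be the prime ideal of those that
vanish on $E_k$. The derivations $D_j=x_j^{-1}\{x_j,\cdot\}$ and the elements of $\ft$
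are diagonal on monomials, so they lie in the Lie algebra of the torus
${\rm Spec}\,\C[\bx^{\pm1}]$. By Lemma \ref{lem_phi}, their span $\fs$ is the
annihilator of the monomials $\hat c_{C,s}$. Let $\fs_k$ be the span of $\ft$ and the
$D_j$ with $j\ne k$, so that $\fs=\fs_k+\C D_k$. The elements of $\fs_k$ are regular at
the generic point of $E_k$ and tangent to $E_k$. Hence they preserve $I_k$.

\begin{lem}\label{lem_mutation}
Suppose that $E_k$ is horizontal and $I_k\neq0$. Then $I_k$ is generated by one
irreducible polynomial $P$, which we choose not divisible by any variable. It is an
eigenvector of $\fs_k$, and $D_kP\notin I_k$. The function $x_k'=P/x_k$ is regular on
$G$, does not vanish identically on $E_k$, and satisfies
\begin{equation}\label{eq_local}
\C[G][x_j^{-1}:j\ne k]=L_k[x_k,x_k']/(x_kx_k'-P).
\end{equation}
\end{lem}

\begin{proof}
Horizontality implies that the monomials $\hat c_{C,s}$ lie in $L_k$, and that the
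zero set $W$ of $I_k$ in the torus ${\rm Spec}\,L_k$ dominates $(\C^*)^{|S|}$ through
them. The tangent spaces of the fibers of this map of tori are spanned by the
images of $\fs_k$ and $D_k$. Since $\fs_k$ is tangent to $W$, the codimension of $W$
is at most one, and it would be zero if $D_k$ were also tangent to $W$. Hence
$I_k=(P)$ and $D_kP\notin I_k$. A diagonal derivation that preserves $(P)$ multiplies
$P$ by a scalar, as one sees by comparing Newton polytopes.

Write $P=x_k^af$, where $a\geq1$ and $f\in\C[G]$ is prime to $x_k$. Then
$x_k^{a-1}\{x_k,f\}=D_kP$, and the right side is non-zero on $E_k$. Hence $a=1$ and
$f=x_k'$. The derivation $\{x_k,\cdot\}$ of $\C(E_k)$ kills all $x_j$ with $j\neq k$,
but does not kill $x_k'$. So the restriction of $x'_k$ to $E_k$ is transcendental over
$L_k/(P)$.

The right side of (\ref{eq_local}) is thus a subring of the left side, and the
inclusion remains injective modulo $x_k$. The two rings agree after inverting $x_k$.
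Therefore they are equal.
\end{proof}

\subsection{A criterion for completeness}

\begin{dfn}
A seed is {\it good} if its variables form a chart, if $I_k=0$ for every frozen $k$,
and if, for every mutable $k$, the divisor $E_k$ is horizontal and $P_k$ generates
$I_k$.
\end{dfn}

\begin{prop}\label{prop_good}
Every mutation of a good seed is good. The generalized cluster structure defined by
a good seed is regular, complete and compatible.
\end{prop}

\begin{proof}
We mutate at $k$. We first check that $P_k$ does not vanish on $E_j$ for $j\neq k$. If
$j$ is frozen, this holds because $I_j=0$ and $x_j$ does not divide $P_k$ as a
polynomial. If $j$ is mutable and $\beta_{kj}\ne0$, then $P_k$ reduces modulo $x_j$ to
a single monomial in the other variables. If $j$ is mutable and $\beta_{kj}=0$, the
vanishing would make $P_k$ and $P_j$ associates in $L_j$. This is impossible, since
$P_k$ is an eigenvector of $D_j$ and $P_j$ is not.

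Thus no $x_j$ divides $x_k'$. By (\ref{eq_local}), $x_k'$ is prime after the $x_j$
with $j\neq k$ are inverted, so it is prime in $\C[G]$. The same equation shows that
the new variables satisfy condition 1) for a chart. They are log-canonical and
satisfy condition 2) because $P_k$ is an eigenvector of $\fs_k$. By (\ref{eq_local})
again, the divisor $\{x_k'=0\}$ is horizontal, with the same ideal $(P_k)$.

Let $j$ be frozen. On $E_j$ we have $x_k'=f/x_k$, where $f\ne0$ is a polynomial in
the variables other than $x_j$ and $x_k$. So the new variables other than $x_j$ are
again algebraically independent on $E_j$.

Let $i\ne k$ be mutable. If $\beta_{ik}=0$, then $P_i$ is unchanged. If
$\beta_{ik}>0$, then $x_i$ divides $v_k$, and on $E_i$ we have
$x_k=p_{k,m_k}u_k^{m_k}/x_k'$. If $\beta_{ik}<0$, we have instead
$x_k=p_{k,0}v_k^{m_k}/x_k'$ on $E_i$. In either case, substitute this expression into
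$\sum_sp_{i,s}(u_i/v_i)^s$. Up to a Laurent monomial, the result is exactly the mutated
polynomial of Definition \ref{dfn_seed}. The substitution is an isomorphism of Laurent
rings that is compatible with restriction to $E_i$. So the mutated polynomial generates
the new ideal $I_i$, and the new seed is good.

Regularity and compatibility follow by induction. In a good seed, $I_j=0$ for frozen
$j$, so the order of a Laurent polynomial along $E_j$ is the lowest power of $x_j$
occurring in it. Hence $\C[G]$ is contained in the upper cluster algebra. Conversely,
let $f$ belong to that algebra. Its expansion in the initial seed shows that it has no
pole on the initial torus or along a frozen $E_j$. It has no pole along a mutable $E_k$,
since all variables of the seed mutated at $k$ are units at the generic point of $E_k$.
Thus $f\in\C[G]$.
\end{proof}

\section{The generalized cluster structure on $G$}\label{sec_boundary}

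\subsection{The initial chart}

The complement of the affine open set $\TT$ in $G$ is a divisor. Let
$x_1,\ldots,x_\ell\in\C[G]$ be equations of its irreducible components. As $\C[G]$ is
factorial with only constant units, the $x_j$ form, up to scalars, a basis of the
character group of $\TT$. By Theorem \ref{thm_torus} they form a chart. The divisors
$E_k$ are of four kinds:

(a) those contained in $G\setminus U$;

(b) the closures of the hypersurfaces $\{c_{C,s}=0\}$ of $X$, for $0<s<m$;

(c) those that meet $\Uc$ but not $X$;

(d) those that meet $U$ but not $\Uc$.

\noindent
The variables of kinds (a), (c) and (d) cut out $G\setminus X$. They are $A$-invariant
eigenvectors of $Z_0$, and they form a system of monomial coordinates on $Y$. We call
them the {\it $Y$-variables}. Each $\hat c_{C,s}$ involves exactly one variable of kind
(b), and different ones involve different variables. Hence $\fs$ projects onto the Lie
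algebra of $Y$.

If $x_k$ is a $Y$-variable, let $Y_k$ be the torus whose coordinates are the other
$Y$-variables. Then
\begin{equation}\label{eq_codim}
\text{the image of $\fs_k$ has codimension at most one in ${\rm Lie}\,Y_k$.}
\end{equation}
For $E_k$ of kind (b), we have $I_k=0$ because $X\cong Y\times\C^{|S|}$. We now examine
the other three kinds.

\begin{lem}\label{lem_a}
If $E_k$ is of kind {\rm (a)}, then $I_k=0$.
\end{lem}

\begin{proof}
The product map $G\times R'\to D$ is smooth by (\ref{eq_r}), and $\phi$ is right
$R'$-invariant. So on functions pulled back by $\phi$, the order along $E_k$ equals the
order along a prime divisor in $D\setminus\Omega$. Suppose that this divisor comes from
the first factor; the other case is the same, with $T$ in place of $S$ and positive and
negative roots exchanged. The divisor is the closure of
$P_S\dot s_\delta\dot w_0P_{S'}\times G$ for some $\delta\in\Gamma\setminus S$.

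Let $e_{-\delta}(t)$ be the root subgroup of $-\delta$. The curve
$(e_{-\delta}(t)\dot s_\delta\dot w_0,\dot w_0)$ crosses the divisor transversally at
$t=0$. Its translates by $P_S\times P_T^-$ on the left and by $P_{S'}\times P_{T'}^-$ on
the right give a submersion along $t=0$. We may therefore compute orders in $t$ along a
general translate. A calculation in $SL_2$ gives, for $t\neq0$,
\[
e_{-\delta}(t)\dot s_\delta\dot w_0\in N_S\,\delta^\vee(-t^{-1})\,\dot w_0\,N_{S'} .
\]
So on a general translate $\phi$ is conjugate to $\chi_S(\delta^\vee(-t))\,\kappa$, where
$\kappa\in G_S$ is general and independent of $t$.

The Dynkin diagram is a tree, so $\delta$ is adjacent to at most one root $\alpha$ of a
given component $C$. Put $e=-\langle\alpha,\delta^\vee\rangle$, or $e=0$ if there is no
such root. In the factor $PGL_m$, the element $\chi_S(\delta^\vee(-t))$ is represented by
a diagonal matrix with $i$ entries equal to $1$ and $m-i$ entries equal to $(-t)^e$. When
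$e>0$, the integer $i$ is the position of $\alpha$ in $C$, counted from one of the two
ends. The $s$-th coefficient of the characteristic polynomial then has order $e[s-i]_+$.
The leading coefficients, for $1\le s\le m$, are algebraically independent functions of a
matrix representing $\kappa$, as is already clear for diagonal $\kappa$. This has two
consequences. First,
\begin{equation}\label{eq_newton}
{\rm ord}_{E_k}(c_{C,s})=e\,[s-i]_++\rho s,\qquad 0\le s\le m,
\end{equation}
for some integer $\rho$. Second, the order of a Laurent polynomial in the $\hat c_{C,s}$
along $E_k$ is the least of the orders of its terms.

The set $G\setminus U$ is a union of symplectic leaves. Hence $D_k$ is regular and tangent
to $E_k$, and all of $\fs$ preserves $I_k$. If $I_k\ne0$, it contains a non-zero eigenvector
of $\fs$. After division by a monomial, this is a linear combination of monomials of $L_k$
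annihilated by $\fs$. Such monomials form a lattice in which the Laurent monomials in the
$\hat c_{C,s}$ of order zero have finite index. By integrality, $I_k$ then contains a
non-zero linear combination of the latter. This contradicts the second consequence above.
\end{proof}

\begin{lem}\label{lem_c}
If $E_k$ is of kind {\rm (c)}, then it is horizontal, and $I_k$ is either zero or generated
by a binomial in the $Y$-variables.
\end{lem}

\begin{proof}
The divisor $E_k$ is $A$-stable. By Lemma \ref{lem_A}, the components of $c$ are
algebraically independent over $\C(E_k)^A$, a field that contains the coordinates of $Y_k$.
So $E_k$ is horizontal, and the polynomial $P$ of Lemma \ref{lem_mutation}, if it exists,
involves only $Y$-variables. By (\ref{eq_codim}) its exponents lie on a line. Being
irreducible, it is a binomial.
\end{proof}

\begin{lem}\label{lem_d}
If $E_k$ is of kind {\rm (d)}, then it is horizontal. Moreover, there are a component $C$ of
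$S$ and a scalar multiple $\lambda_k$ of a character of $Y_k$ such that $I_k$ is generated by
\begin{equation}\label{eq_char}
\sum_{s=0}^m c_{C,s}\,(-\lambda_k)^{m-s}.
\end{equation}
\end{lem}

\begin{proof}
The matrices in $GL_m$ whose largest Krylov space has dimension $j$ form an irreducible set
of codimension $m-j$. Since $\phi$ is a submersion, $E_k$ dominates the divisor of $G_S$ given
by $j=m-1$ in one factor $C$. A general element of that divisor has general characteristic
polynomials, so $E_k$ is horizontal.

At a general point of $E_k$, the largest Krylov space of $\phi_C$ is an invariant hyperplane.
Let $\lambda\in\C(E_k)$ be the eigenvalue of $\phi_C$ on the quotient line. It is a root of
$\det(t-\phi_C)$, and it is $A$-invariant by (\ref{eq_feedback}).

We claim that the coordinates of $Y_k$ are algebraically independent on $E_k$. If not, the
generator $P$ of $I_k$ involves only these coordinates. By (\ref{eq_local}), $\C(E_k)$ is then
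a field of rational functions in $c_{C,1}$ over a subfield containing $c_{C,2},\ldots,c_{C,m}$.
The polynomial $\det(t-\phi_C)$ is linear in $c_{C,1}$ and has non-zero constant term, so it is
irreducible over $\C(E_k)$. As $m\geq2$, this contradicts the existence of $\lambda$.

By the claim, the restriction of ${\rm ord}_{E_k}$ to $\C(G)^A=\C(Y)$ has residue field
$\C(Y_k)$. This residue field is also $\C(E_k)^A$, because $E_k$ is the preimage of a prime
divisor under the principal bundle $G\to A\backslash G$. Hence $\lambda\in\C(Y_k)$.

The function $\nu=\lambda^m/c_{C,m}$ is algebraic over the field generated by the
$\hat c_{C,s}$, so it is annihilated by $\fs_k$. Now let $h\in Z_0$, and put
$\tau(h)=(d\alpha_C)(h)/\alpha_C(h)$. By (\ref{eq_phi}), up to a scalar and conjugation by a
diagonal matrix,
\[
\phi_C(hg)={\rm diag}(\tau(h),1,\ldots,1)\,\phi_C(g).
\]
Multiplication by this diagonal matrix preserves the Krylov spaces and the eigenvalue
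$\lambda$, and multiplies the determinant by $\tau(h)$. Therefore $\nu(hg)=\tau(h)^{-1}\nu(g)$.
The character $\tau$ of $Z_0$ is non-trivial, since the $\alpha-d\alpha$ are linearly
independent. By (\ref{eq_codim}), the images of $\fs_k$ and $\fz_0$ together span
${\rm Lie}\,Y_k$, and $\nu$ is an eigenvector for all of it. Hence $\nu$, and so $\lambda$, is a
scalar multiple of a character of $Y_k$. Denote the latter function by $\lambda_k$.

The Laurent polynomial (\ref{eq_char}) now lies in $I_k$. It is irreducible, being linear in
$c_{C,1}$ with invertible coefficient and non-zero remainder. By Lemma \ref{lem_mutation} it
generates $I_k$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm_main}
Let $G$ be a simply connected complex simple group and $(S,T,d)$ a BD-triple. There is a regular
and complete generalized cluster structure on $G$ which is compatible with
$\{\,,\,\}_{\fl,\fl'}$ for every $\fl$ in the class of $(S,T,d)$ and every $\fl'$ in the class of
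its mirror. All its variables are irreducible in $\C[G]$ and are eigenvectors of $Z\times Z'$. Each
exchange polynomial of its initial seed is a binomial or, up to a Laurent monomial and a scalar,
the characteristic polynomial of some $\phi_C$ evaluated at a multiple of a Laurent monomial.
\end{thm}

\begin{proof}
In the chart $\bx$ above, declare $k$ frozen if $I_k=0$ and mutable otherwise. Divisors of kinds
(a) and (b) are frozen, and every mutable divisor is horizontal. Since the divisors of kinds (c)
and (d) are horizontal, each $c_{C,s}$ with $0<s<m$ is its variable of kind (b) times a unit on
$U$. Units on $U$, such as $c_{C,m}$, are scalar multiples of Laurent monomials in the variables
of kind (a).

For mutable $k$, let $P_k$ be the generator of $I_k$ given by Lemma \ref{lem_mutation}. By Lemmas
\ref{lem_c} and \ref{lem_d}, it has the shape required in Definition \ref{dfn_seed}, with $m_k=1$
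or $m_k=m$, except that its terms may carry non-zero scalars. We must check skew-symmetrizability
and remove the scalars.

Let $\hat y_k$ be the ratio of the last term of $P_k$ to the first. The exponent of a mutable
variable $x_j$ in $\hat y_k$ is $b_{kj}$. For $j\ne k$, the polynomial $P_k$ is an eigenvector of
$D_j$, so $D_j\hat y_k=0$. The eigenvalues of $D_k$ on the terms of $P_k$ form an arithmetic
progression, because the $\hat c_{C,s}$ are Casimirs. They are not all equal, by Lemma
\ref{lem_mutation}. Hence
\begin{equation}\label{eq_dual}
\{\log x_j,\log\hat y_k\}=\delta_{jk}\,\epsilon_k,\qquad \epsilon_k\ne0 .
\end{equation}
Computing $\{\log\hat y_j,\log\hat y_k\}$ in two ways gives $b_{jk}\epsilon_k=-b_{kj}\epsilon_j$.
Thus $\epsilon_j/\epsilon_k$ is rational whenever $b_{jk}\neq0$. Reversing the order of the terms of
$P_k$ changes the signs of $\epsilon_k$ and of the $k$-th row of $(b_{kj})$. We may therefore arrange
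that all these ratios are positive. Then $(b_{kj})$ is skew-symmetrizable.

To remove the scalars, we find a point of $\TT$ at which, for each mutable $k$, all terms of $P_k$
are equal. By (\ref{eq_dual}), the $\hat y_k$ are scalar multiples of multiplicatively independent
characters of $Y$. For each $C$ that occurs in Lemma \ref{lem_d}, choose one index $k_C$ attached to
it. Consider the following functions on $Y$: the $\hat y_k$ with $k$ of kind (c), the
$(-\lambda_{k_C})^m/c_{C,m}$, and the $\lambda_k/\lambda_{k_C}$ for the other indices $k$ attached to
$C$. They too are multiples of independent characters, so they all equal $1$ at some point of $Y$.
Choose the coordinates in $(\C^*)^{|S|}$ so that $c_{C,s}=(-\lambda_{k_C})^s$ for these $C$. This is the
required point. Rescale the variables so that they equal $1$ there. Then, after division by a constant,
each $P_k$ has all its scalars equal to $1$.

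We have obtained a seed. It is good for every choice of $V$ and $V'$, because $\TT$ and the ideals $I_k$
do not depend on that choice. The theorem follows from Proposition \ref{prop_good}.
\end{proof}

If $w_0=-1$, every BD-triple is its own mirror, and we may take $\fl'=\fl$.

\begin{cor}\label{cor_main}
Let $G$ be simply connected of type $B_n$, $C_n$, $D_{2n}$, $E_7$, $E_8$, $F_4$ or $G_2$. For every
Belavin--Drinfeld class of Poisson Lie structures on $G$, there is a regular and complete generalized
cluster structure on $G$ compatible with all the brackets in the class. In the other types, the same
holds for every triple that is invariant under $-w_0$.
\end{cor}

\subsection{The exponents of the frozen variables}

The definition in \cite{GSV18} extends the matrix $(b_{kj})$ by columns $b_{kf}$ indexed by the frozen
variables, which mutate by the usual rule. It requires that
\begin{equation}\label{eq_floor}
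p_{k,s}=\tilde p_{k,s}\prod_f
x_f^{\lfloor s[b_{kf}]_+/m_k\rfloor+\lfloor(m_k-s)[-b_{kf}]_+/m_k\rfloor}.
\end{equation}
Here the $\tilde p_{k,s}$ are monomials in the frozen variables with
$\tilde p_{k,0}=\tilde p_{k,m_k}=1$. The sequence $(\tilde p_{k,s})$ is reversed by mutation at $k$ and
is unchanged by all other mutations.

\begin{prop}\label{prop_floor}
Suppose that whenever $\alpha\in S$ is adjacent to $\delta\in\Gamma\setminus S$, the root $\alpha$ is an
end of its component and $\langle\alpha,\delta^\vee\rangle=-1$. Suppose that the same holds for $T$. Then
the structure of Theorem \ref{thm_main} satisfies (\ref{eq_floor}). The hypothesis holds for every
BD-triple in types $A$ and $C$.
\end{prop}

\begin{proof}
For a frozen $f$ and a mutable $k$, let $n_s$ be the exponent of $x_f$ in $p_{k,s}$, and put
$b_{kf}=n_{m_k}-n_0$. A mutation either reverses the sequence $(n_s)$ or adds to it an affine function of
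$s$ with integer slope. By induction, a variable of kind (b) never occurs in $p_{k,0}$ or $p_{k,m_k}$. The
variables of kind (b) therefore supply monomials $\tilde p_{k,s}$ with the required behavior.

Let $f$ be of another kind. By (\ref{eq_newton}) and the hypothesis, in every seed the sequence $(n_s)$ is
either affine, or has an integer slope that increases by $1$ at a single point, $s=1$ or $s=m_k-1$. In
particular it is monotone, and its minimum is $0$. Up to reversal, it is $\rho s$, or $\rho s+[s-m_k+1]_+$,
or $\rho s+[s-1]_+$, with $\rho\geq0$. In each case $n_s=\lfloor sb_{kf}/m_k\rfloor$, which gives
(\ref{eq_floor}). Since $n_{m_k}=[b_{kf}]_+$ and $n_0=[-b_{kf}]_+$, the rule of Definition \ref{dfn_seed}
changes the columns $b_{kf}$ by matrix mutation.

In types $A$ and $C$ the Dynkin diagram is a path. In type $C$, the unique long simple root belongs to
neither $S$ nor $T$, and $\langle\alpha,\delta^\vee\rangle\geq-1$ for every short simple root $\alpha$. So
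the hypothesis holds.
\end{proof}

\end{document}
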